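# Residual finiteness of pure, affine and hyperbolic-type Artin groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every pure Artin group is residually torsion-free nilpotent and residually finite. We also prove that an Artin group is residually finite whenever its Coxeter group is affine or word hyperbolic. This covers all Artin groups of extra-large type and all Artin groups on three generators. The main tool is a faithful action of the pure Artin group on sequences of unipotent elements of a Kac–Moody group.

## 1. Introduction

Let $(W,S)$ be a Coxeter system with $S$ finite and Coxeter matrix $(m_{st})$. Let $A$ be its Artin group and $a\mapsto\bar a$ the projection $A\to W$. The kernel $P$ is the *pure Artin group*. It is a long-standing question whether $A$ is always residually finite.

**Previous results.** Artin groups of spherical type are linear, by Bigelow, Krammer, Cohen–Wales and Digne [1]. Residual finiteness is also known for:

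- even Artin groups of FC type, and certain amalgams over retracts [2];
- Artin groups whose presentation graph has no triangle and no square with all labels 2 (Goldman [3]);
- various other two-dimensional Artin groups, including most three-generator ones (Squier [4], Jankiewicz [5], Meyer [6]).

These results leave open the triangle groups $(2,3,n)$ with $n\ge7$ odd, and extra-large type in general. The affine case is recorded as unknown in [7]. Residual torsion-free nilpotence was proved for pure braid groups by Falk–Randell, and for pure Artin groups of spherical type by Marin [8]. In 2026 OpenAI announced solutions of the word problem and of the $K(\pi,1)$ conjecture for all Artin groups [9]; neither statement supplies finite quotients.

**New results.**

**Theorem A.** *For every $(W,S)$, the pure Artin group $P$ is residually torsion-free nilpotent (hence bi-orderable) and residually finite.*

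**Theorem B.** *If $W$ is an affine Coxeter group, then $A$ is residually finite.*

**Theorem C.** *If $W$ is word hyperbolic, then $A$ is residually finite.*

Theorem C has no restriction on dimension. By Moussong's theorem [10, §12.6], $W$ is hyperbolic unless it has an irreducible affine standard parabolic subgroup of rank at least 3, or two commuting infinite standard parabolic subgroups. This gives the following.

**Corollary D.** *Every Artin group on three generators is residually finite. So is every Artin group of large type without a $(3,3,3)$ triangle, and in particular every Artin group of extra-large type.*

We do not prove that every Artin group is residually finite. Theorem A holds in general, but our passage from $P$ to $A$ uses the hypotheses of Theorem B or C.

**Method and credit.** Section 2 defines an action of $P$ modelled on the braiding of Stokes data [11]. It is a commutative analogue of the braid symmetries of Kashiwara–Kim–Oh–Park, who proved faithfulness in finite type [12]. Section 3 proves faithfulness by a Morse argument with convex functions, which resemble support functions of Mirković–Vilonen polytopes. The broad plan of measuring layers by a height over spherical cosets is inspired by [9], but no result of [9] or [12] is used. Section 4 extracts finite and nilpotent quotients of $P$. Sections 5 and 6 construct versions that are periodic under a finite-index subgroup of $W$.

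## 2. The action

### 2.1. Conventions

Let $V$ be the real vector space with basis $(\alpha_s)_{s\in S}$ and form $(\alpha_s,\alpha_t)=-2\cos(\pi/m_{st})$. We regard its elements as functions on $V^*$. A root $\beta=w\alpha_s$ has a coroot $\beta^\vee=(\beta,\cdot)\in V^*$, a wall $\{\beta=0\}$ and a reflection $r_\beta x=x-\beta(x)\beta^\vee$.

Let $C=\{x:\alpha_s(x)\ge0\text{ for all }s\}$. A linear function is *positive at $w$* if it is positive on the interior of $wC$. The roots $w\alpha_s$ are *simple at $w$*. The Tits cone $WC$ is convex, and a point of it with finite stabilizer has a neighbourhood meeting only the walls through that point [10, App. D].

Paths in $A$ are paths in its Cayley graph. The edge from $a$ to $as$ is *ascending*, and its *root* is $\bar a\alpha_s$. A subset $T\subset S$ is *spherical* if $W_T$ is finite. In that case $A_T$ embeds in $A$, and the prefix order on $A_T$ is a lattice in which $s\vee t$ is the alternating word of length $m_{st}$ [13].

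A *system* $\Omega$ consists of sets $\Omega_w$ for $w\in W$ and bijections $\theta:\Omega_w\to\Omega_{ws}$ for all $w,s$, such that all minimal galleries from $w$ to $w'$ give the same composite $\theta_{w,w'}$. It suffices to check this in finite residues of rank two. A system defines a right action of $A$ on $\bigsqcup_w\Omega_w$, and of $P$ on $\Omega_1$. The two maps across an edge need not be mutually inverse.

### 2.2. A Kac–Moody algebra

We use a standard unfolding, as in [14]. Let $J=\prod_m\{1,\dots,m-1\}$, where $m$ runs over the finite values of $m_{st}$ with $s\ne t$. Define a graph on $I=S\times J$ as follows, for $s\ne t$.

- If $m=m_{st}<\infty$, join $(s,j)$ to $(t,j')$ when $j,j'$ differ by $\pm1$ in coordinate $m$ and agree elsewhere.
- If $m_{st}=\infty$, join $(s,j)$ to $(t,j)$ by a double edge.

Let $\mathfrak g$ be the symmetric Kac–Moody algebra of this graph over $\mathbb Q$ [15]. Write $\eta_i$ for its simple roots, $\Gamma=\mathbb Z^I$ for its root lattice and $\Psi$ for its set of roots.

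Let $s\in S$ act on $\Gamma$ by the product of the commuting reflections in the $\eta_{(s,j)}$. This defines an action of $W$ through the Weyl group of $\mathfrak g$. Indeed, for $m=m_{st}<\infty$ the graph on $\{s,t\}\times J$ is a union of diagrams $A_{m-1}$, and $st$ acts as a product of their Coxeter elements.

Put $c_j=\prod_m\sin(\pi j_m/m)>0$. Regard elements of $\Gamma$ as functions on $V^*$ by setting $\eta_{(s,j)}(x)=c_j\alpha_s(x)$. The identity $\sin(u-v)+\sin(u+v)=2\cos v\sin u$ gives

$$\gamma(\alpha_s^\vee)=\sum_jc_j\,(\gamma,\eta_{(s,j)})\qquad(\gamma\in\Gamma).\tag{1}$$

Hence $(w\gamma)(wx)=\gamma(x)$, and every element of $\Psi$ is either positive or negative at each $w$. Let $\Psi(w)$ be the set of those positive at $w$. For $\beta=w\alpha_s$, put

$$\Psi_\beta=\Psi(w)\setminus\Psi(ws)=\{w\eta_{(s,j)}:j\in J\},\qquad \mathfrak l_\beta=\bigoplus_{\eta\in\Psi_\beta}\mathfrak g_\eta .$$

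The elements of $\Psi_\beta$ are mutually orthogonal real roots. They are exactly the elements of $\Psi$ that, as functions, are positive multiples of $\beta$.

### 2.3. Stokes data

For $k\in\mathbb Z$ put
$$\mathfrak n_k(w)=\bigoplus_{\gamma\in\Psi(w)}\mathfrak g_{(-1)^k\gamma}.$$
Let $U_k(w)$ be the pro-unipotent group whose Lie algebra is the product of these root spaces. Its coordinate ring $\mathcal O(U_k(w))$ is the polynomial ring in the coordinates of $\log u$. Give a coordinate along $\mathfrak g_{(-1)^k\gamma}$ the *degree* $\gamma$. Set
$$\mathcal S(w)=\prod_{k\in\mathbb Z}U_k(w).$$
We call the component $u_k$ the *$k$-th layer*. A polynomial function on $\mathcal S(w)$ involves finitely many layers.

Given $w,w'$, let $R_k=R_k(w,w')$ and $L_k=L_k(w,w')$ be the subgroups corresponding to $\mathfrak n_k(w)\cap\mathfrak n_k(w')$ and $\mathfrak n_k(w)\cap\mathfrak n_{k+1}(w')$. The group $L_k$ is finite dimensional. The multiplication maps
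$$R_k\times L_k\to U_k(w),\qquad L_{k-1}\times R_k\to U_k(w')$$
are isomorphisms of schemes, because the Lie algebras split as direct sums of these graded subalgebras. Define the isomorphism
$$\theta_{w,w'}:\mathcal S(w)\to\mathcal S(w'),\qquad (r_kl_k)_k\longmapsto(l_{k-1}r_k)_k .$$
It regroups the formal product $\cdots u_{-1}u_0u_1\cdots$.

These maps form a system. To see this, let $w,w',w''$ lie in order on a minimal gallery. An element of $\Psi(w)$ has signs $(+,+,+)$, $(+,+,-)$ or $(+,-,-)$ at these three chambers. Factor $u_k=r_km_kl_k$ accordingly. Then $\theta_{w,w'}$ gives $(l_{k-1}r_km_k)_k$, and $\theta_{w',w''}$ sends this to $(m_{k-1}l_{k-1}r_k)_k=\theta_{w,w''}(u)$.

Thus each $a\in A$ gives an isomorphism $\Theta_a:\mathcal S(1)\to\mathcal S(\bar a)$.

**Theorem 2.1.** *If no component of the graph on $I$ has finite type, then $\Theta_g\neq\mathrm{id}$ for every $g\in P\setminus\{1\}$.*

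The hypothesis can always be arranged by adding a generator with all labels $\infty$, since every component then contains a double edge. This replaces $A$ by $A*\mathbb Z$ and $W$ by $W*\mathbb Z/2$.

## 3. Proof of faithfulness

Fix a nonzero polynomial function $F$ on $\mathcal S(1)$. Put $F_a=F\circ\Theta_a^{-1}$ and
$$\mathcal C_k=\{a\in A: F_a\text{ depends only on the layers }\le k\}.$$
We will show that these sets are connected, as are their sublevel sets for a certain height.

### 3.1. The top layer

**Lemma 3.1.**

1. *$\mathcal C_k$ is closed under descending edges.*
2. *Let $a\in\mathcal C_k$, and let $b$ be reached from $a$ by ascending over a minimal gallery. Then $b\in\mathcal C_{k+1}$. Moreover, $b\in\mathcal C_k$ if and only if $F_a$ is invariant under right multiplication of $u_k$ by $L_k(\bar a,\bar b)$.*
3. *If $T$ is spherical, any two elements of $\mathcal C_k\cap aA_T$ are joined to a common element by ascending paths in this set.*

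*Proof.* Use the variables $r_j,l_j$ for the pair $(\bar a,\bar b)$. The condition $a\in\mathcal C_k$ says that only $r_j,l_j$ with $j\le k$ occur. The condition $b\in\mathcal C_k$ says that, in addition, $l_k$ does not occur. This proves (1) and (2).

Suppose $bs,bt\in\mathcal C_k$ and $m_{st}<\infty$. The group $L_k$ for the step from $b$ to $b(s\vee t)$ is generated by the groups $L_k$ for the steps to $bs$ and $bt$. So $b(s\vee t)\in\mathcal C_k$ by (2).

Now let $a_1,a_2\in\mathcal C_k\cap aA_T$. The finite set $\mathcal C_k\cap[a_1\wedge a_2,\,a_1\vee a_2]$ contains ascending paths from $a_1\wedge a_2$ to both $a_i$. We have just shown that its ascending edges are locally confluent. Newman's diamond lemma gives (3). ∎

Fix $k$ and write $\mathcal C=\mathcal C_k$. The Chevalley involution shifts the layers by one, compatibly with $\theta$ and with degrees. So in proofs we may take $k$ even.

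For $a\in\mathcal C$, write $F_a=\sum_j\phi_j\psi_j$, where $\phi_j\in\mathcal O(U_k(\bar a))$ and the $\psi_j$ are linearly independent functions of the lower layers. Call the $\phi_j$ the *coefficients* of $F_a$. Let $E(a)$ be the smallest graded subspace that contains them and is stable under left translations. Under the derivative of left translation, $\mathfrak g_\eta$ lowers degrees by $\eta$, so $E(a)$ is finite dimensional. It contains the constants, since a unipotent action has an invariant vector.

For $x\in V^*$ define
$$f_a(x)=\max\{\gamma(x):E(a)_\gamma\ne0\},\qquad E^x(a)=\bigoplus_{\gamma(x)=f_a(x)}E(a)_\gamma .$$
The function $f_a$ is convex and nonnegative. It vanishes identically if $a\in\mathcal C_{k-1}$. Conversely, if it vanishes at an interior point of $\bar aC$, then $a\in\mathcal C_{k-1}$.

**Lemma 3.2.** *Let $as\in\mathcal C$, $\alpha=\bar a\alpha_s$ and $R=R_k(\bar a,\bar as)$.*

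1. *If $\alpha(x)\ge0$, then $f_{as}(x)=f_a(x)$.*
2. *If $\alpha(x)>0$, restriction to $R$ maps $E^x(as)$ onto $E^x(a)$.*
3. *If $\alpha(x)\ge0$, then $f_a(x)\le f_a(r_\alpha x)$.*
4. *If $\mathfrak l_\alpha$ kills a nonzero element of $E(a)_\gamma$, then $\gamma(\alpha^\vee)\le0$.*

*Proof.* Write $U_k(\bar a)=RL$ and $U_k(\bar as)=L'R$. The subgroup $R$ is normal in both. By Lemma 3.1, $E(a)$ consists of right $L$-invariant functions. We regard these as functions on $R$, and then left translation by $L$ becomes conjugation.

Let $E_0\subset\mathcal O(R)$ be the smallest graded left $R$-stable subspace containing the coefficients of $F_a$. Then $E(a)$ is generated from $E_0$ by $\mathfrak l_\alpha$, which lowers degrees by positive multiples of $\alpha$.

The space $\mathcal O(L')\otimes E_0$ is graded, is stable under left translation by $L'R$, and contains the coefficients of $F_{as}$. So it contains $E(as)$. On the other hand, the coefficients of $F_a$ are spanned by the functions $r\mapsto\phi(l'r)$, where $\phi$ is a coefficient of $F_{as}$ and $l'\in L'$. Hence restriction to $R$ maps $E(as)$ onto $E_0$.

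Degrees in $\mathcal O(L')$ are nonpositive multiples of $\alpha$. So for $\alpha(x)\ge0$, both $f_a(x)$ and $f_{as}(x)$ equal the maximum of $\gamma(x)$ over the degrees of $E_0$. For $\alpha(x)>0$ we also have $E^x(a)\subset E_0$. This proves (1) and (2).

For each $\eta\in\Psi_\alpha$, the subalgebra $\mathfrak{sl}_2$ attached to $\eta$ acts integrably on $\mathfrak n_k(\bar a)\cap\mathfrak n_k(\bar as)$, and hence on $\mathcal O(R)$. An element of degree $\gamma$ has weight $-(\gamma,\eta)$. So if $n=(\gamma,\eta)>0$, the operator $e_\eta^n$ is injective in degree $\gamma$. Together with formula (1) of §2.2, this gives (4).

It also shows that if $\gamma$ is a degree of $E(a)$, then so is
$$\gamma'=\gamma-\sum_{\eta\in\Psi_\alpha}\max(0,(\gamma,\eta))\,\eta .$$
We have $r_\alpha\gamma'=\gamma+\sum_\eta\max(0,-(\gamma,\eta))\,\eta$. Therefore $\gamma'(r_\alpha x)\ge\gamma(x)$ when $\alpha(x)\ge0$, which gives (3). ∎

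### 3.2. Localization

Define $\rho\in V^*$ by $\alpha_s(\rho)=1$ for all $s$. Put
$$O=\sum_s\mathbb R_{\ge0}\,\alpha_s^\vee,\qquad D_0=C\cap(\rho-O),\qquad D=WD_0 .$$
Since $wx\in x-O$ for $x\in C$, we have $D=WC\cap\bigcap_ww(\rho-O)$. So $D$ is convex. It also has the following property.

**(D)** *Each $x\in D$ has finite stabilizer. If $\beta(x)=0$ for a root $\beta$, then $x+\tau\beta^\vee\in D$ for all small $\tau$.*

To check this, let $x=\rho-\sum_s\lambda_s\alpha_s^\vee\in D_0$ with $\lambda_s\ge0$, and let $T=\{t:\alpha_t(x)=0\}$. For $t\in T$ we get $\sum_{s\in T}\lambda_s(\alpha_s,\alpha_t)\ge1$, and in particular $\lambda_t>0$. By Perron–Frobenius, the form is positive definite on the span of these $\alpha_t$. So the stabilizer $W_T$ is finite. If $v$ is a small vector in the span of the $\alpha_t^\vee$, $t\in T$, then $x+wv\in C$ for some $w\in W_T$. This point lies in $\rho-O$ because the $\lambda_t$ are positive.

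Let $a\in A$ and $x\in D$. Among the chambers containing $x$, there is a unique one $wC$ closest to $\bar aC$. The walls between the two are those of the roots positive at $\bar a$ and negative at $x$. Let $a_x$ be the end of a descending path from $a$ over a minimal gallery to $w$. Put
$$\mathcal R(a,x)=a_xA_T,\qquad T=\{t:(w\alpha_t)(x)=0\}.$$
Say that $y$ is *near* $x$ if every wall meeting $[x,y]$ contains $x$. Such points form a neighbourhood of $x$. We use three properties.

**(L1)** *Let $\alpha=\bar a\alpha_s$. If $\alpha(x)>0$, then $(as)_x=a_x$. If $\alpha(x)=0$, then $(as)_x=a_xt$, where the edge from $a_x$ to $a_xt$ has root $\alpha$. In both cases $\mathcal R(as,x)=\mathcal R(a,x)$.*

**(L2)** *If $y\in D$ is near $x$, then $(a_x)_y=a_y$ and $\mathcal R(a,y)\subset\mathcal R(a,x)$.*

**(L3)** *If $a\in\mathcal C$, the descending path from $a$ to $a_x$ lies in $\mathcal C$, and the functions $f$ along it agree at all points near $x$.*

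The first case of (L1), and (L2), follow by concatenating minimal galleries. In the second case of (L1), write $\overline{a_x}=\bar av$. Then $\overline{(as)_x}=\bar asv$, and only the wall of $\alpha$ separates these two chambers. So $sv=vt$ for some $t\in S$, with lengths adding. Let $v^-\in A$ be a reduced word for $v$ with each letter inverted. Then $s^{-1}v^-=v^-t^{-1}$, so $asv^-=av^-t$. Finally, (L3) follows from Lemma 3.2(1).

### 3.3. The height

For $a\in\mathcal C$ put $\mu(a)=\inf_Df_a$.

**Lemma 3.3.** *The infimum is attained, and the set of values of $\mu$ is well ordered.*

*Proof.* On a chamber $wC$ we have $f_a=f_b$ for some $b\in\mathcal C$ with $\bar b=w$, by (L3). The degrees of $E(b)$ lie in $w\mathbb N^I$. So the infimum of $f_a$ on $wD_0$ has the form
$$m(B)=\min_{x\in D_0}\max_{\gamma\in B}\gamma(x),\qquad B\subset\mathbb N^I\text{ finite}.$$
This minimum is attained because $D_0$ is a polyhedron.

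If each element of $B$ is coordinatewise at most some element of $B'$, then $m(B)\le m(B')$. By the lemmas of Dickson and Higman, every infinite sequence of finite subsets of $\mathbb N^I$ contains such a pair with $B$ before $B'$. So the numbers $m(B)$ form a well-ordered set. Both claims follow. ∎

Let $Z(a)\subset D$ be the convex set of minimizers. Define the *height*
$$h(a)=(\mu(a),-\dim Z(a)),$$
ordered lexicographically. Its values are well ordered. Convexity gives the following.

**(G)** *Let $h_0=(\mu_0,-d)$, and let $x\in D$ satisfy $f_a(x)=\mu_0$. Whether $h(a)<h_0$, and whether $h(a)=h_0$, depend only on the germ of $f_a$ at $x$.*

A point of a convex set $Z\subset D$ is *generic* if it lies in the relative interior and every wall through it contains $Z$. Generic points are dense in $Z$.

**Lemma 3.4.** *Let $as\in\mathcal C$ and $\alpha=\bar a\alpha_s$. Then $h(as)\le h(a)$, and $Z(a)$ has a generic point $x$ with $\alpha(x)\ge0$. If $h(as)=h(a)$, we can take $x$ generic in $Z(as)$ as well.*

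*Proof.* By Lemma 3.2(3), $r_\alpha$ maps $Z(a)\cap\{\alpha\le0\}$ into $Z^+=Z(a)\cap\{\alpha\ge0\}$. So $\dim Z^+=\dim Z(a)$. By Lemma 3.2(1), $f_{as}=\mu(a)$ on $Z^+$. This gives the inequality, and any generic point of $Z^+$ has the required properties. ∎

The next lemma deals with the possibility that $Z(a)$ is not a single point.

**Lemma 3.5.** *Let $a\in\mathcal C$, and let $y,z$ lie in the relative interior of $Z(a)$, with $y\in\bar aC$. Suppose that $a_zt\in\mathcal C$, and that the root $\beta$ of the edge from $a_z$ to $a_zt$ vanishes on $Z(a)$. Then $\beta=\bar a\alpha_s$ for some $s$, and $as\in\mathcal C$.*

*Proof.* A degree that attains the maximum defining $f_a$ at a relative interior point of $Z(a)$ is constant on $Z(a)$. Hence $E^y(a)=E^z(a)$. Let $\eta\in\Psi(\bar a)$ satisfy $\eta(y)=0$. Then $\mathfrak g_\eta$ preserves this space, and kills it unless $\eta$ vanishes on $Z(a)$.

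Since $\beta(z)=0$, the root $\beta$ is positive at $\bar a$. Expand it in the simple roots at $\bar a$. All those that occur vanish at $y$. If they all vanish on $Z(a)$, then they are all positive at $\overline{a_z}$. As $\beta$ is simple at $\overline{a_z}$, it must then be one of them.

Suppose instead that one of them does not vanish on $Z(a)$. Then $\mathfrak l_\beta$ is spanned by iterated brackets of simple root vectors at $\bar a$. In each bracket all entries preserve $E^z(a)$, and at least one kills it. So $\mathfrak l_\beta$ kills $E^z(a)$.

Apply Lemma 3.2(2) along the path from $a$ to $a_z$. At every step $\mathfrak l_\beta$ lies in the Lie algebra of $R$, so it commutes with restriction. Therefore $\mathfrak l_\beta$ kills $E^z(a_z)$. By Lemma 3.2(4), every degree $\gamma$ of $E^z(a_z)$ has $\gamma(\beta^\vee)\le0$. By (L3) and (D), it follows that $z+\tau\beta^\vee\in Z(a)$ for small $\tau>0$. This contradicts the vanishing of $\beta$ on $Z(a)$.

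So $\beta=\bar a\alpha_s$, and $as\in\mathcal C_{k+1}$. Write $f^+$ for the functions attached to $\mathcal C_{k+1}$. The function $F_{as}$ depends on layer $k+1$ only through the factor $l_k$. Hence $f^+_{as}=c\max(0,-\beta)$ for some $c\ge0$. By (L1), $(as)_z=a_zt\in\mathcal C_k$. So $f^+_{as}$ vanishes near $z$ by (L3). Thus $c=0$ and $as\in\mathcal C_k$. ∎

### 3.4. Connectivity

**Proposition 3.6.** *If $a,a'$ are joined by a path in $\mathcal C$, they are joined by one on which $h\le\max(h(a),h(a'))$.*

*Proof.* Choose a path whose largest height $h_0=(\mu_0,-d)$ is as small as possible. Suppose that $h_0>h(a),h(a')$, and let $\mathcal C^-=\{b\in\mathcal C:h(b)<h_0\}$. For $h(b)=h_0$ and $x\in Z(b)$, put
$$N(b,x)=\mathcal R(b,x)\cap\mathcal C^- .$$
By Lemmas 3.1(3) and 3.4, this set is connected or empty.

*Claim. If $N(b,z)$ is nonempty for one generic $z\in Z(b)$, then it is nonempty for every generic $z$, and these sets lie in one component of $\mathcal C^-$.*

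The relative interior of $Z(b)$ is connected. So it suffices to compare generic points $z,z'$ near one relative interior point $y$. By (L2), both $N(b,z)$ and $N(b,z')$ lie in $N(b,y)$, which is connected or empty. It remains to show that $N(b,z)\ne\emptyset$ implies $N(b,z')\ne\emptyset$.

By Lemmas 3.1(3) and 3.4, there is an ascending path $b_z=a_0,\dots,a_n$ in $\mathcal R(b,z)\cap\mathcal C$ with $h(a_i)=h_0$ for $i<n$ and $h(a_n)<h_0$. Its roots vanish at $z$, and hence on $Z(b)$. We construct an ascending path $b_y=a_0',\dots,a_n'$ in $\mathcal C$ with the same roots and with $(a_i')_z=a_i$. For $i=0$ this equality is (L2).

Suppose $a'_i$ has been constructed. Its chamber contains $y$. By (L3) and Lemma 3.2(1), $f_{a_i'}=\mu_0$ at all points of $Z(b)$ near $y$. If $i<n$, then (G) at $z$ gives $h(a_i')=h_0$. So $Z(a_i')$ has the same affine span as $Z(b)$, and contains $y,z$ in its relative interior. Lemma 3.5 and (L1) now provide $a_{i+1}'$.

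At the end, (G) at $z$ gives $h(a'_n)<h_0$. Then (G) at $z'$ gives $(a_n')_{z'}\in\mathcal C^-$. This element lies in $\mathcal R(b,z')$ by (L1) and (L2). The claim follows.

When the sets in the claim are nonempty, call their component $\kappa(b)$. By Lemma 3.4 and (L1), adjacent vertices of height $h_0$ have a common generic point at which their sets $N$ coincide. So if $\kappa$ is defined at one of them, it is defined at the other and has the same value.

Take a maximal subpath $b_1,\dots,b_m$ of height $h_0$, and let $e,e'\in\mathcal C^-$ be the vertices before and after it. By Lemma 3.4, $e=b_1s$ for some $s$. Choose a generic $x\in Z(b_1)$ at which the root of this edge is nonnegative. Then $f_e(x)=\mu_0$. By (L3) and (G), the descending path from $e$ to $e_x$ lies in $\mathcal C^-$. By (L1) it ends in $N(b_1,x)$.

Thus $e\in\kappa(b_1)$, and likewise $e'\in\kappa(b_m)=\kappa(b_1)$. So every such subpath can be bypassed inside $\mathcal C^-$. This contradicts the choice of $h_0$. ∎

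**Corollary 3.7.** *Each $\mathcal C_k$ is connected or empty.*

*Proof.* Every finite path in $A$ lies in some $\mathcal C_k$. So it suffices to show that two elements of $\mathcal C_{k-1}$ joined in $\mathcal C_k$ are joined in $\mathcal C_{k-1}$. Both have the least possible height $(0,-\dim D)$. By Proposition 3.6 they are joined by a path of that constant height.

Let $b$ be a vertex of this path. Since $\rho\in D$, no wall contains $Z(b)$. So a generic $z\in Z(b)$ lies in an open chamber. As $f_{b_z}(z)=0$, we get $b_z\in\mathcal C_{k-1}$.

If $z,z'$ are generic and near $y\in Z(b)$, then $b_z,b_{z'}\in\mathcal R(b,y)\cap\mathcal C_{k-1}$. This set is connected by Lemma 3.1(3). So the component of $\mathcal C_{k-1}$ containing $b_z$ depends only on $b$. It is constant along the path, by Lemma 3.4 and (L1). At an endpoint $b$ it contains $b$, by Lemma 3.1(1). ∎

### 3.5. Proof of Theorem 2.1

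Since no component has finite type, there is $\gamma=\sum_in_i\eta_i$ with all $n_i$ positive integers and all $(\gamma,\eta_i)\le0$ [15, Thm. 4.3]. By formula (1), $\gamma(\alpha_s^\vee)\le0$ for all $s$.

Let $\chi_i$ be the additive character of $U_0(1)$ given by the coordinate along $\mathfrak g_{\eta_i}$. Take $F=\prod_i\chi_i(u_0)^{n_i}$ and $k=0$. Then $1\in\mathcal C_0$ and $f_1=\sum_in_i\max(0,\eta_i)$. For $x\in D\subset\rho-O$ we have
$$f_1(x)\ge\gamma(x)\ge\gamma(\rho)=f_1(\rho),$$
and the first inequality is strict unless $x\in C$. So $\rho\in Z(1)\subset C$. In particular, every $\alpha_s$ is positive on the relative interior of $Z(1)$.

No generator $s$ lies in $\mathcal C_0$, by Lemma 3.1(2). The edge from $s^{-1}$ to $1$ has root $-\alpha_s$, so Lemma 3.4 gives $h(s^{-1})>h(1)$. Thus $1$ is an isolated vertex of $\{a\in\mathcal C_0:h(a)\le h(1)\}$. This set is connected by Corollary 3.7 and Proposition 3.6, so it equals $\{1\}$. It contains every $g\in P$ with $F_g=F$. Hence $F_g\ne F$ for $g\in P\setminus\{1\}$. ∎

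## 4. Proof of Theorem A

Assume the hypothesis of Theorem 2.1, and fix $g\in P\setminus\{1\}$. The polynomial $F_g-F$ is nonzero and has no constant term. Choose a monomial $x_1\cdots x_d$ occurring in it, where $x_i$ is the coordinate of $\log u_{k_i}$ along a basis vector $e_i\in\mathfrak g_{\gamma_i}$.

Let $\Lambda=\mathbb Q[\epsilon_1,\dots,\epsilon_d]/(\epsilon_1^2,\dots,\epsilon_d^2)$. For functions $\lambda_i:k_i+2\mathbb Z\to\mathbb Q$, define a $\Lambda$-point $u^\lambda$ of $\mathcal S(1)$ by
$$\log u^\lambda_k=\sum_{i:\ k_i\equiv k\ (2)}\lambda_i(k)\,\epsilon_ie_i .$$
The coefficient of $\epsilon_1\cdots\epsilon_d$ in $(F_g-F)(u^\lambda)$ is multilinear in the $\lambda_i$ and involves finitely many of their values. It is nonzero when each $\lambda_i$ is the indicator function of $k_i$. On a finite set, polynomials span all functions, and so do geometric progressions with nonzero rational ratio. Therefore:

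**(∗)** *We can arrange that $g$ moves $u^\lambda$, either with all $\lambda_i$ polynomials, or with all $\lambda_i$ geometric progressions.*

Here we take polynomials, of degree at most $n$. For $\emptyset\ne B\subset\{1,\dots,d\}$ put $\epsilon_B=\prod_{i\in B}\epsilon_i$ and $\gamma_B=\sum_{i\in B}\gamma_i$. Let $\Omega_w$ be the set of $\Lambda$-points of $\mathcal S(w)$ of the form
$$\log u_k=\sum_B\epsilon_B\,\xi_B(k),\qquad\xi_B(k)\in\mathfrak g_{\gamma_B}\cap\mathfrak n_k(w),$$
subject to one condition. Each $\xi_B$ can be nonzero for at most one parity of $k$, and on that parity class it must be a polynomial of degree at most $n|B|$. Then $\Omega_w$ is a finite-dimensional affine space over $\mathbb Q$, and $u^\lambda\in\Omega_1$.

By the Baker–Campbell–Hausdorff formula, $\theta_{w,ws}$ replaces $\xi_B(k)$ by a sum of two parts:

- the term $\xi_B(k-1)$ if $\gamma_B$ changes sign, and $\xi_B(k)$ otherwise;
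- a combination of iterated brackets of elements $\xi_{B_j}(k)$ and $\xi_{B_j}(k-1)$, over partitions $B=\bigsqcup_jB_j$ into at least two parts, with coefficients depending on $k$ only through its parity.

This triangular map respects the degree bounds. So it is a polynomial isomorphism $\Omega_w\to\Omega_{ws}$, and $\Omega$ is a system.

Consider the functions on $\Omega_1$ that are products of linear coordinates of $\xi_{B_1},\dots,\xi_{B_r}$, with the $B_j$ pairwise disjoint. They span a finite-dimensional $P$-module, on which $g$ acts nontrivially. Filter it by $r$. On the graded pieces, $P$ acts by tensor products of shifts of polynomials, which are unipotent. So the image of $P$ is a unipotent group of rational matrices, and hence torsion-free nilpotent.

Only finitely many spaces $\Omega_w$ and maps $\theta$ occur, since they depend only on the signs of those $\gamma_B$ that lie in $\Psi$. If no sign changes across a wall, then $\theta$ is the identity across it. Reducing modulo a large prime gives the following.

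**Proposition 4.1.** *Assume the hypothesis of Theorem 2.1, and let $g\in P\setminus\{1\}$. There is a system of finite sets in which $g$ acts nontrivially on $\Omega_1$, and in which the two maps across an edge are mutually inverse unless that edge crosses one of finitely many walls.*

So $P$ is residually torsion-free nilpotent and residually finite. Both properties pass to subgroups, so the remark after Theorem 2.1 gives Theorem A in general. ∎

For Theorems B and C we use the following observation. Suppose a finite-index subgroup $Q\le W$ acts on a system $\Omega$, by maps $\Omega_w\to\Omega_{qw}$ commuting with $\theta$. Then $A$ acts on $Q\backslash\bigsqcup_w\Omega_w$. This is a disjoint union of finitely many fibres, and $\Omega_1$ embeds in it. Elements outside $P$ are already detected by the residually finite group $W$.

## 5. Proof of Theorem B

We may assume that $W$ is irreducible. There are numbers $n_s>0$ such that $\sum_sn_s\alpha_s$ lies in the radical of the form on $V$. Then $(n_sc_j)_{(s,j)\in I}$ is a positive null vector of the Cartan matrix of $\mathfrak g$. So every component is a symmetric affine diagram, and Theorem 2.1 applies without enlarging $S$.

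By the loop realization [15, Ch. 7], the $\mathfrak n_k(w)$ are subalgebras of $\mathring{\mathfrak g}[t,t^{-1}]$ for a split semisimple Lie algebra $\mathring{\mathfrak g}$. The Lie algebra of $U_0(w)$ is a $\mathbb Q[[t]]$-lattice in $\mathring{\mathfrak g}((t))$. That of $U_1(w)$ is a $\mathbb Q[[t^{-1}]]$-lattice in $\mathring{\mathfrak g}((t^{-1}))$.

A finite-index subgroup $Q\le W$ acts through translations of the Weyl group of $\mathfrak g$. So $Q$ acts $\mathbb Q(t)$-linearly on $\mathring{\mathfrak g}\otimes\mathbb Q(t)$, multiplying root spaces by powers of $t$. The element $q$ carries $\mathfrak n_k(w)$ to $\mathfrak n_k(qw)$.

Let $g\in P\setminus\{1\}$. By (∗), $g$ moves a point $u=u^\lambda$ with $u_{k-2}=\varphi(u_k)$, where $\varphi(\epsilon_i)=z_i\epsilon_i$ and $z_i\in\mathbb Q^\times$. In this section, group elements are $\Lambda$-points that are trivial modulo $(\epsilon_1,\dots,\epsilon_d)$.

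**A deformed system.** Let $\Phi_+$ and $\Phi_-$ be automorphisms that multiply each $\epsilon_i$ by a unit of $\mathbb Q[[t]]$ and of $\mathbb Q[[t^{-1}]]$, respectively. Then $\Phi_+$ preserves every $U_0(w)$, and $\Phi_-$ preserves every $U_1(w)$.

Given $(v_+,v_-)\in U_0(w)\times U_1(w)$ and $w'\in W$, there are unique $x\in L_0(w,w')$ and $y\in L_1(w,w')$ such that
$$(v_+',v_-')=\bigl(y\,v_+\Phi_+(x)^{-1},\ y\,v_-\Phi_-(x)^{-1}\bigr)\in U_0(w')\times U_1(w').\tag{2}$$
Indeed, $y\in U_0(w')$ and $\Phi_-(x)\in U_1(w')$ automatically. So the conditions are $\Phi_+^{-1}(v_+)\in R_0x$ and $yv_-\in R_1$, and these determine $x$ and $y$.

The map (2) is bijective, because $x,y$ are recovered from $y^{-1}v'_+\in R_0$ and $v_-'\Phi_-(x)\in R_1$. Along a minimal gallery, $L_k(w,w')$ and $L_k(w',w'')$ lie in $L_k(w,w'')$. So uniqueness shows that the maps (2) form a system.

In both directions, $x$ and $y$ depend on only finitely many coefficients of the data. So the maps and their inverses are continuous in $(v_\pm,\Phi_\pm)$ for the $t$-adic and $t^{-1}$-adic topologies.

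For $(\Phi_+,\Phi_-)=(\mathrm{id},\varphi)$, we recover the action of §2.3 on sequences with $u_{k-2}=\varphi(u_k)$. The dictionary is $v_+=u_0$, $v_-=u_{-1}^{-1}$, $x=l_0$ and $y=l_{-1}$.

**A finite-dimensional subsystem.** For an integer $M>0$ put
$$\Phi(\epsilon_i)=\frac{1+z_it^M}{1+t^M}\,\epsilon_i,\qquad N=\exp\Bigl(\bigoplus_{B\neq\emptyset}\epsilon_B\,(1+t^M)^{-|B|}\,\mathring{\mathfrak g}[t,t^{-1}]\Bigr).$$
Let the subscripts $+$ and $-$ denote Laurent expansion at $0$ and at $\infty$. Define
$$\Omega_w=\{v\in N: v_+\in U_0(w),\ v_-\in U_1(w)\}.$$
In logarithmic coordinates this is a finite-dimensional vector space, because all pole orders are bounded.

The group $N$ contains $y$ and $\Phi(x)$. So (2) restricts to polynomial isomorphisms $\Omega_w\to\Omega_{w'}$, given by $v\mapsto yv\Phi(x)^{-1}$. The group $Q$ preserves $N$ and commutes with $\Phi$, so it acts on this system.

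For large $M$, define $v\in\Omega_1$ by
$$\log v=\frac{\log u_0-t^M\log u_{-1}}{1+t^M}.$$
As $M\to\infty$, we have $(v_+,v_-)\to(u_0,u_{-1}^{-1})$ and $(\Phi_+,\Phi_-)\to(\mathrm{id},\varphi)$. Since $g$ moves $u$, continuity shows that $g$ moves $v$ for large $M$.

Thus $A$ acts by polynomial automorphisms on a finite disjoint union of affine spaces over $\mathbb Q$, and $g$ moves a rational point. The generators and their inverses involve finitely many denominators. Reduction modulo a large prime gives a finite $A$-set on which $g$ acts nontrivially. ∎

## 6. Proof of Theorem C

Let $W$ be hyperbolic. Replacing it by $W*\mathbb Z/2$, we may use Proposition 4.1. We will make that system periodic by repeated cutting and pasting, in the spirit of the combination theorems for quasiconvex subgroups [17].

### 6.1. Marked systems

We use two published results.

- The Davis complex $X$ has a $W$-invariant piecewise hyperbolic CAT($-1$) metric (Moussong; see [10, §12.6]).
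- Quasiconvex subgroups of $W$ are separable (Haglund–Wise [16]).

The vertices of $X$ are the elements of $W$, and its cells correspond to finite residues. From now on, a wall is the fixed set in $X$ of a reflection. Walls are convex and locally finite, and their stabilizers act cocompactly on them.

Write $\operatorname{pr}_Y$ for the projection to a closed convex set $Y$. Fix $\delta$ larger than the diameter of every cell, and large enough for the first of these standard facts.

**(H1)** For $y\in Y$, the geodesic $[x,y]$ passes within $\delta$ of $\operatorname{pr}_Yx$. If $d(\operatorname{pr}_Yx,\operatorname{pr}_Yx')>\delta$, then $[x,x']$ passes within $\delta$ of both projections.

**(H2)** If $G_1,G_2\le W$ act cocompactly on $Y_1,Y_2$, then $G_1\cap G_2$ acts cocompactly on the intersection of their closed $r$-neighbourhoods, for every $r\geq0$.

By separability, choose a torsion-free normal subgroup $W_0$ of finite index, no element of which exchanges the two sides of a wall. An element of $W_0$ that normalizes a finite subgroup centralizes it, since the commutators lie in both groups.

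A *marked system* $(\Omega,\mathcal A,Q)$ consists of a system $\Omega$ of finite sets, a quasiconvex subgroup $Q\le W_0$ acting on it, and a $Q$-invariant set $\mathcal A$ of co-oriented walls with finitely many orbits. We require:

**(M1)** Across an edge whose wall is not in $\mathcal A$, the two maps $\theta$ are mutually inverse.

**(M2)** Each 2-cell has a vertex on the negative side of all the walls of $\mathcal A$ crossing it.

Proposition 4.1 gives a marked system with $Q=1$, by co-orienting its finitely many exceptional walls away from $1$.

For finite $\mathcal B\subset\mathcal A$, let $G_{\mathcal B}\le W_0$ be the subgroup preserving each wall of $\mathcal B$, and let $Y_{\mathcal B}$ be the intersection of these walls. In particular $G_\emptyset=W_0$ and $Y_\emptyset=X$. Call $\mathcal B$ *open* if $Q_{\mathcal B}=Q\cap G_{\mathcal B}$ has infinite index in $G_{\mathcal B}$.

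If $\mathcal B$ is open, the unique axis of a nontrivial element of $G_{\mathcal B}$ lies in every wall of $\mathcal B$. So $Y_{\mathcal B}\ne\emptyset$, the reflections in these walls generate a finite group, and $|\mathcal B|$ is bounded. It follows that $Q_{\mathcal B}$ is the full stabilizer of $\mathcal B$ in $Q$. By (H2), $G_{\mathcal B}$ acts cocompactly on $Y_{\mathcal B}$.

The *complexity* is the largest size of an open set, or $-1$ if there is none. Complexity $-1$ means that $Q$ has finite index in $W$.

**Proposition 6.1.** *Given a marked system of complexity $n\ge0$ and a finite set $\Sigma\subset W$, there is a marked system of smaller complexity with the same fibres and maps over $\Sigma$.*

This implies Theorem C. Take $\Sigma$ to be the vertex set of the gallery traced by a word for $g$. Apply the proposition until the complexity is $-1$, and use the observation at the end of §4.

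### 6.2. Proof of Proposition 6.1

**Step 1: normalizing the action.** Define transport across an edge by $\theta$ in the direction of the co-orientation, and by the inverse of that map in the other direction. For an unmarked wall, use either direction. By (M2), transport around each 2-cell is trivial. Since $X$ is simply connected, transport identifies all the fibres.

The group $Q$ permutes the finitely many parallel sections. Replace it by the finite-index subgroup fixing them all. This does not change the open sets. We now have:

**(N)** If $q\in Q$ and no wall of $\mathcal A$ separates $w$ from $qw$, then $q$ acts on $\Omega_w$ as $\theta_{w,qw}$.

**Step 2: local models.** Let $\mathcal B$ be open of size $n$. The smallest parabolic subgroup containing its reflections is finite, and is the stabilizer of a finite residue $R$. The group $G_{\mathcal B}$ normalizes this parabolic subgroup, and hence centralizes it. So $G_{\mathcal B}$ preserves both sides of each wall crossing $R$. By maximality of $n$, the walls of $\mathcal A$ crossing $R$ are exactly those of $\mathcal B$.

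Let $p:W\to R$ be the gate map. Thus $p(w)$ is the vertex of $R$ on the same side as $w$ of every wall crossing $R$. The map $p$ is $G_{\mathcal B}$-invariant, and it takes minimal galleries to minimal galleries with repetitions.

Put $\Omega^{\mathcal B}_w=\Omega_{p(w)}$, with maps $\theta_{p(w),p(w')}$, and let $G_{\mathcal B}$ act by identity maps between fibres. Then $(\Omega^{\mathcal B},\mathcal B,G_{\mathcal B})$ is a marked system.

The bijections $\tau_w=\theta_{p(w),w}:\Omega_w^{\mathcal B}\to\Omega_w$ commute with $\theta$ across every edge $(w,ws)$ whose wall is not in $\mathcal A\setminus\mathcal B$. There are two cases.

- If the wall crosses $R$, both routes from $p(w)$ to $ws$ are minimal galleries.
- Otherwise $p(w)=p(ws)$. The direction away from $R$ extends a minimal gallery, and the other direction follows from (M1).

The walls of $\mathcal A\setminus\mathcal B$ divide $W$ into regions, which $Q_{\mathcal B}$ permutes. If $q\in Q_{\mathcal B}$ preserves the region of $w$, then (N) gives $q\tau_w=\theta_{w,qw}\tau_w=\tau_{qw}$. Keep $\tau$ on one region in each orbit, and redefine it on the others by equivariance. Now $\tau$ is $Q_{\mathcal B}$-equivariant, and it commutes with $\theta$ across the same edges as before.

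**Step 3: projections.** Let $K$ be a closed neighbourhood of the orbit $Q\cdot1$, of radius large enough to contain $\Sigma$ and meet every wall of $\mathcal A$. It is quasiconvex.

Let $\mathcal B$ be open, $y\in Y_{\mathcal B}$, and $k\in K$ a point nearest to $y$. Every wall of $\mathcal B$ contains a geodesic from $y$ to $K$, and so passes uniformly close to $k$. Hence there are finitely many $Q$-orbits of open sets. Enlarge the radius so that $K$ meets $Y_{\mathcal B}$ for every open $\mathcal B$.

Let $\mathcal B$ be open of size $n$, and put $Y=Y_{\mathcal B}$. Define
$$Y^0_{\mathcal B}=\operatorname{pr}_Y(K)\ \cup\bigcup_{H\in\mathcal A\setminus\mathcal B}\operatorname{pr}_Y(H).$$
We claim that this set lies within bounded distance of $K$. By (H2), it is then bounded modulo $Q_{\mathcal B}$.

For $\operatorname{pr}_Y(K)$, the claim follows from (H1) and quasiconvexity. Now let $H\in\mathcal A\setminus\mathcal B$, $x\in H$ and $k\in H\cap K$. We may assume that the projections of $x$ and $k$ are more than $\delta$ apart. Then $H$ passes within $\delta$ of both.

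Since $H$ passes close to $\operatorname{pr}_Y(K)$, it belongs to one of finitely many $Q_{\mathcal B}$-orbits. Also, $G_{\mathcal B\cup\{H\}}$ acts cocompactly on the set of points of $Y$ within $\delta$ of $H$, and this set contains $\operatorname{pr}_Yx$. As $\mathcal B\cup\{H\}$ is not open, a finite-index subgroup of $G_{\mathcal B\cup\{H\}}$ lies in $Q$. The claim follows.

Define the 1-Lipschitz function
$$\phi_{\mathcal B}(x)=d(\operatorname{pr}_Yx,\,Y^0_{\mathcal B}).$$
It vanishes on $K$ and on every wall of $\mathcal A\setminus\mathcal B$. For distinct open sets $\mathcal B,\mathcal B'$ of size $n$, we have the Behrstock-type inequality
$$\min(\phi_{\mathcal B}(x),\phi_{\mathcal B'}(x))\le\delta.\tag{3}$$

To prove it, let $z,z'$ be the projections of $x$ to $Y$ and to $Y'=Y_{\mathcal B'}$. Each of $\mathcal B,\mathcal B'$ has a wall not in the other. So $\operatorname{pr}_Yz'\in Y^0_{\mathcal B}$ and $\operatorname{pr}_{Y'}z\in Y^0_{\mathcal B'}$. If $\phi_{\mathcal B}(x)>\delta$, then $[x,z']$ passes within $\delta$ of $z$. All of $[x,z']$ projects to $z'$ in $Y'$. So $z'$ is within $\delta$ of $\operatorname{pr}_{Y'}z$, which proves (3).

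**Step 4: a larger group.** Let $\mathcal B_1,\dots,\mathcal B_m$ represent the orbits of open sets of size $n$. Write $G_j,Q_j,Y_j,Y^0_j,\phi_j$ for the associated objects.

The elements $a\in G_j$ with $d(Y_j^0,aY_j^0)\le20\delta$ form finitely many double cosets of $Q_j$. The group $Q_j$ is quasiconvex, and hence separable. So there is a finite-index subgroup $G_j'\le G_j$ containing $Q_j$ such that
$$d(Y_j^0,aY_j^0)>20\delta\qquad(a\in G_j'\setminus Q_j).\tag{4}$$

Let $\hat Q$ be the abstract amalgam of $Q$ with all the $G_j'$ along the $Q_j$. It maps to $W_0$. Its Bass–Serre tree has *$Q$-vertices* $aQ$, *$G$-vertices* $aG_j'$ and edges $e=aQ_j$. Put $\phi_e=\phi_j\circ a^{-1}$ and $Y_e^0=aY_j^0$. By (3) and (4), distinct edges $e,e'$ satisfy

- $\min(\phi_e,\phi_{e'})\le\delta$ if they share a $Q$-vertex;
- $\phi_e+\phi_{e'}>20\delta$ if they share a $G$-vertex.

Given $x\in X$, orient $e$ towards its $Q$-vertex if $\phi_e(x)\le5\delta$, and towards its $G$-vertex otherwise. Each vertex has at most one outgoing edge. So if there is a sink $v(x)$, then all edges point towards it. An edge $e$ not containing the sink is then followed by an outgoing edge, and therefore
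$$\phi_e(x)\le\delta\quad\text{or}\quad\phi_e(x)>15\delta.\tag{5}$$

If $x$ moves by at most $\delta$, only edges at $v(x)$ can change direction. So the sink persists and moves by at most one step. For $x\in K$, the base vertex $Q$ is the sink. Hence $v(x)$ exists for all $x$, and $v$ is $\hat Q$-equivariant. The kernel of $\hat Q\to W_0$ fixes the base vertex, so it lies in $Q$ and is trivial.

Next we show that $\hat Q$ is quasiconvex. Let $a\in\hat Q$, and let $e$ be an edge of the tree between $Q$ and $aQ$. At the points $1$ and $a$ of $X$, condition (5) holds for every edge. These two points orient $e$ oppositely. By (H1), the geodesic $[1,a]$ passes within $2\delta$ of $Y_e^0$.

Choose such a point of $[1,a]$ for each edge $e$ in order, and add the two endpoints. Consecutive points lie uniformly close to a common translate of $K$ or of some $Y_j$. So do the subsegments between them, and these subsegments cover $[1,a]$. The sets $K$ and $Y_j$ lie within bounded distance of $\hat Q\cdot1$. Thus $\hat Q$ is quasiconvex.

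**Step 5: gluing.** By translation, each vertex $v$ of the tree carries a system $\Omega^v$ with marked walls $\mathcal A_v$. At $Q$ these are $(\Omega,\mathcal A)$, and at $G_j'$ they are $(\Omega^{\mathcal B_j},\mathcal B_j)$. Each edge $e$ carries bijections $\tau_e$ from Step 2. These families are $\hat Q$-equivariant.

We need one property of the walls.

**(W)** If $H\in\mathcal A_u$ and $x\in H$, then $H\in\mathcal A_{v(x)}$, with the same co-orientation.

To see this, follow the oriented path from $u$ to $v(x)$. No wall is lost on leaving a $G$-vertex. If $H$ were lost on leaving a $Q$-vertex along $e$, then $\phi_e(x)=0$, contrary to the direction of $e$.

So $\hat{\mathcal A}=\hat Q\mathcal A$ has a well-defined invariant co-orientation. Put $\hat\Omega_w=\Omega_w^{v(w)}$. If the two ends of an edge of $X$ have the same sink $v$, use the maps of $\Omega^v$ across it. Otherwise their sinks span an edge $e$ of the tree, and we identify the two systems by $\tau_e$.

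We check this on a cell $\sigma$ of dimension at most two. The sinks of its points are pairwise equal or adjacent. So they form one vertex, or the two ends of one edge $e$. In the second case $\phi_e\ge4\delta$ on $\sigma$. Hence the two ends of $e$ mark the same walls through $\sigma$, and $\tau_e$ is an isomorphism between their systems over $\sigma$.

In either case, (W) shows that $(\hat\Omega,\hat{\mathcal A})$ is isomorphic over $\sigma$ to some $(\Omega^v,\mathcal A_v)$. The braid relations, (M1) and (M2) are all conditions on such cells. So $(\hat\Omega,\hat{\mathcal A},\hat Q)$ is a marked system. It agrees with $\Omega$ over $\Sigma\subset K$.

Finally, let $\mathcal B$ be open for the new system. Its walls have a common point, so by (W) a $\hat Q$-translate of $\mathcal B$ lies in $\mathcal A$. This translate is open for $Q$, and so $|\mathcal B|\le n$. If $|\mathcal B|=n$, then $\mathcal B$ is a translate of some $\mathcal B_j$. That is impossible, because $\hat Q$ contains the finite-index subgroup $G_j'$ of $G_j$. So the complexity has decreased. This proves Proposition 6.1 and Theorem C. ∎

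## References

1. S. Bigelow, J. Amer. Math. Soc. 14 (2001); D. Krammer, Ann. of Math. 155 (2002); A. Cohen and D. Wales, Israel J. Math. 131 (2002); F. Digne, J. Algebra 268 (2003).
2. R. Blasco-García, C. Martínez-Pérez and L. Paris, *Poly-freeness of even Artin groups of FC type*, Groups Geom. Dyn. 13 (2019); R. Blasco-García, A. Juhász and L. Paris, *Note on residual finiteness of Artin groups*, arXiv:1709.08538.
3. K. Goldman, *2-dimensional Shephard groups*, arXiv:2411.15434.
4. C. Squier, *On certain 3-generator Artin groups*, Trans. Amer. Math. Soc. 302 (1987).
5. K. Jankiewicz, *Residual finiteness of certain 2-dimensional Artin groups*, Adv. Math. 405 (2022); *Splittings of triangle Artin groups*, Groups Geom. Dyn. 18 (2024); *Finite stature in Artin groups*, arXiv:2307.15209.
6. G. Meyer, *Residual finiteness of $A_{2,3,2n}$ triangle Artin groups*, arXiv:2412.07063.
7. S. Hughes, T. Ng, K. Ragosta, N. Scherich and Y. Verberne, *Spherical and affine Artin groups, finite quotients, and the isomorphism problem*, arXiv:2609.27171.
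8. M. Falk and R. Randell, *Pure braid groups and products of free groups*, Contemp. Math. 78 (1988); I. Marin, *Residual nilpotence for generalizations of pure braid groups*, in *Configuration Spaces*, 2012.
9. OpenAI, *Harmonic heights and the Artin $K(\pi,1)$ conjecture*, preprint, 2026. For the announcement on the word problem, see S. O'Brien, arXiv:2606.13296.
10. M. Davis, *The Geometry and Topology of Coxeter Groups*, Princeton, 2008.
11. P. Boalch, *G-bundles, isomonodromy, and quantum Weyl groups*, Int. Math. Res. Not. (2002).
12. M. Kashiwara, M. Kim, S.-j. Oh and E. Park, *Braid symmetries on bosonic extensions*, arXiv:2408.07312; *Faithful action of braid group on bosonic extensions*, arXiv:2512.03425.
13. E. Brieskorn and K. Saito, Invent. Math. 17 (1972); P. Deligne, Invent. Math. 17 (1972); H. van der Lek, thesis, Nijmegen, 1983.
14. L. Paris, *Artin monoids inject in their groups*, Comment. Math. Helv. 77 (2002).
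15. V. Kac, *Infinite Dimensional Lie Algebras*, 3rd ed., Cambridge, 1990.
16. F. Haglund and D. Wise, *Coxeter groups are virtually special*, Adv. Math. 224 (2010).
17. R. Gitik, *Ping-pong on negatively curved groups*, J. Algebra 217 (1999).
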